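\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\be}{\mathbf E}
\newcommand{\bp}{\mathbf P}
\newcommand{\ch}{\mathcal H}
\newcommand{\ca}{\mathcal A}
\newcommand{\cg}{\mathcal G}
\newcommand{\cq}{\mathcal Q}
\newcommand{\crr}{\mathcal R}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\1}{\mathbf 1}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Mott's law for a fractional noise]{Mott's law for the 1-d Anderson Hamiltonian driven by a fractional spatial noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-dimensional Schr\"odinger operator whose potential is a fractional noise with any Hurst parameter $H\in(0,1)$. At every Fermi energy, we prove that its ac-conductivity, averaged over frequencies in $(0,\nu]$, is equivalent to $\frac{\pi}{6}n^2\gamma^{-3}\nu^2\log^2(1/\nu)$ as $\nu\downarrow0$. Here $n$ is the density of states and $\gamma$ is the Lyapounov exponent. This is the law predicted by Mott and Berezinskii. The proof reduces the problem to pairs of resonant eigenfunctions and counts those pairs with a renewal theorem.
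\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Laplacian perturbed by a Gaussian noise is one of the basic continuous models of a disordered medium. In dimension one it reads
\begin{equation}\label{eq:H}
\ch=-\Delta+\dot W,\qquad
\be[\dot W(\phi)\dot W(\psi)]=\int_\R\hat\phi(\xi)\overline{\hat\psi(\xi)}\,\mu(\xi)\,d\xi .
\end{equation}
Our main example is the fractional noise, $\mu(\xi)=c_H|\xi|^{1-2H}$. Up to a sign and a rescaling, $\ch$ generates the parabolic Anderson model.

The large time behavior of that model reflects the edge of the spectrum. For noises rougher than white noise, that is $H<\frac12$, Chakraborty, Chen, Gao and Tindel \cite{CCGT} showed that the principal eigenvalue on $(-t,t)$ is of order $(\log t)^{1/(1+H)}$, extending \cite{Ch}. Much more is known for white noise: see \cite{DL20,KKY} for $d=1$ and \cite{HL,KPZ} for $d=2,3$. Away from the edge, Dumaz and Labb\'e \cite{DL24} proved Anderson localization for the one-dimensional white noise.

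A localized medium carries no direct current, but it does absorb energy from a slowly oscillating field. This absorption depends on \emph{pairs} of eigenfunctions. Let $E_1<E_2<\cdots$ be the Dirichlet eigenvalues of $\ch$ on $[-L,L]$, let $\phi_i$ be real normalized eigenfunctions, and set $x_{ij}=\int x\phi_i(x)\phi_j(x)\,dx$. By Kubo's formula, the conductivity at zero temperature and Fermi energy $E$, averaged over frequencies in $(0,\nu]$, is
\begin{equation}\label{eq:kubo}
\sigma_L(\nu)=\frac{\pi}{2L\nu}\,\be\sum_{E_i\le E<E_j\le E_i+\nu}(E_j-E_i)\,x_{ij}^2 .
\end{equation}
One first lets $L\to\infty$ and then $\nu\downarrow0$.

Mott \cite{Mo} argued that in dimension $d$ this quantity is of order $\nu^2\log^{d+1}(1/\nu)$, and that it comes from pairs of states hybridized at a distance of order $\log(1/\nu)$. Berezinskii \cite{Be} recovered this law for $d=1$ and weak disorder by a summation of diagrams. Further non-rigorous derivations are in \cite{KLP,ISOI}. The closest rigorous result is due to Klein, Lenoble and M\"uller \cite{KLM}. For the lattice Anderson model in its localized regime, they obtained the upper bound $C\nu^2\log^{d+2}(1/\nu)$, which has one logarithm too many. To our knowledge, neither the predicted upper bound nor a matching lower bound has been proved for a random Schr\"odinger operator, even when $d=1$.

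In this note we prove Mott's law for the operator \eqref{eq:H}, with its exact constant, at every energy and for every strength of the noise. We work under the following assumption.

\begin{hypothesis}\label{hyp}
The noise $\dot W$ is centered and Gaussian. Its spectral density $\mu$ is even, and for some $\alpha\in(0,1)$ and $m,C>0$ we have
\[
C^{-1}\min(|\xi|^{\alpha},|\xi|^{-m})\le\mu(\xi)\le C\max(|\xi|^{\alpha},|\xi|^{-\alpha}).
\]
\end{hypothesis}

This covers fractional noise for all $H\in(0,1)$, in particular white noise and the rough noises of \cite{CCGT}. It also covers the Ornstein--Uhlenbeck process. Our first statement identifies the two quantities which enter the law.

\begin{theorem}\label{thm:1}
Assume Hypothesis~\ref{hyp}. The Lyapounov exponent $\ga(E)$ of the equation $\ch\psi=E\psi$ is positive for every $E\in\R$. Moreover there is a continuous function $n>0$ such that $\frac1{2L}\be\,\#\{i:E_i\in J\}\to\int_Jn$ as $L\to\infty$, for every bounded interval $J$.
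\end{theorem}

The central result gives the asymptotic distribution of the dipole moments $x_{ij}$ between close energy levels.

\begin{theorem}\label{thm:2}
Assume Hypothesis~\ref{hyp} and fix $E\in\R$. Let $F$ be a compactly supported Lipschitz function on $\{(e,e'):e\le e'\}$ which vanishes on the diagonal, and set
\[
\mathcal T_L(\nu,F)=\frac1{2L}\,\be\sum_{i<j}F\Big(\frac{E_i-E}{\nu},\frac{E_j-E}{\nu}\Big)x_{ij}^2 .
\]
Then
\[
\lim_{\nu\downarrow0}\limsup_{L\to\infty}\bigg|\frac{\mathcal T_L(\nu,F)}{\nu^2\log^2(1/\nu)}-\frac{n(E)^2}{2\ga(E)^3}\iint_{e<e'}F(e,e')\,de\,de'\bigg|=0 .
\]
\end{theorem}

A suitable choice of $F$ gives the announced law.

\begin{theorem}[Mott's law]\label{thm:3}
Under Hypothesis~\ref{hyp}, for every Fermi energy $E\in\R$,
\[
\lim_{\nu\downarrow0}\limsup_{L\to\infty}\bigg|\frac{\sigma_L(\nu)}{\nu^2\log^2(1/\nu)}-\frac{\pi\,n(E)^2}{6\,\ga(E)^3}\bigg|=0 .
\]
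\end{theorem}

This is the frequency average of the formula $\frac\pi2n^2\ga^{-3}\nu^2\log^2(1/\nu)$. The statement applies to every thermodynamic limit of \eqref{eq:kubo}, so we will not need to discuss convergence in $L$. Its form does not change when $\ch$ is multiplied by a positive constant. It therefore holds for the operator $-(\frac12\Delta+\dot W)$ of \cite{CCGT}, with the corresponding $n$ and $\ga$.

The proofs are organized as follows.

\noindent\emph{(i)} Theorem~\ref{thm:1} and the decay of eigenfunctions rest on classical tools: Furstenberg's argument \cite{Fu} for non-stationary products, as in \cite{Go}, and spectral averaging, as in \cite{KS}.

\noindent\emph{(ii)} Each pair of eigenfunctions is assigned to a pair of points $a<b$, and the noise is resampled next to those points. We prove an estimate of Minami type \cite{Mi} which holds conditionally on the rest of the noise; its proof adapts an idea of \cite{CGK}. This estimate removes all atypical environments. In the remaining ones Mott's two-level picture is asymptotically exact, with an interaction matrix as in \cite{HS}.

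\noindent\emph{(iii)} The logarithm of the tunnelling amplitude between $a$ and $b$ is, up to endpoint terms, an additive functional of the noise. A pair contributes only when this functional is within $O(1)$ of $\log\nu$. This explains why one logarithm of \cite{KLM} disappears, and it turns the problem into a renewal theorem. Renewal theorems for stationary sequences appear in \cite{La}. We need one for a noise with long memory. Its proof uses weak limits in the manner of \cite{Ba}, and the notion of essential value from \cite{Sc}.

Our treatment of tunnelling is one-dimensional, and it does not address Mott's law for $d\ge2$.

\smallskip\noindent
\textbf{Notations.} We write $V=\dot W$, $\theta_xV=V(x+\cdot)$ and $\ka=1-\alpha$. Energies lie in a fixed compact interval $I$. Constants $c,C>0$ may depend on $\mu$, $I$ and $F$. The letter $\Xi$ stands for a nonnegative random variable each of whose moments is bounded uniformly in $E\in I$, in the spatial parameters and in $\nu$. All of these may change from line to line. For a $C^1$ function $\psi$ we set $\Psi=(\psi,\psi')$, and similarly for other letters. For $v,v'\in\R^2$ we set $\sin(v,v')=|\det(v,v')|/(|v||v'|)$. The standard Gaussian density is $p$.

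\section{Preliminaries}

This section collects the facts about the noise and about the differential equation which are used throughout.

\subsection{Description of the noise}
Hypothesis~\ref{hyp} gives $\be|W(x)-W(y)|^2\le C|x-y|^{\ka}$ for $|x-y|\le1$. Hence the primitive $W$ is continuous, and
\[
M(x)=1+\sup\{|W(y)-W(z)|:y,z\in[x-3,x+3]\}
\]
has Gaussian tails. The shift is mixing, since the spectral measure has a density.

\begin{lemma}\label{lem:conc}
For integers $r\ge1$ we have $\bp\big(\sum_{j=0}^{r-1}M(j)>Cr\big)\le e^{-cr^\ka}$.
\end{lemma}

\begin{proof}
The sum equals $r+\sup_fV(f)$, where $f$ ranges over sums of $r$ signed indicators of intervals with bounded overlap. Such an $f$ satisfies $\|f\|_2^2\le Cr$ and $|\hat f(\xi)|\le Cr\min(1,|\xi|^{-1})$. Splitting the frequencies at $1/r$ and $r$ gives $\be V(f)^2\le Cr^{1+\alpha}$. We conclude by the Borell--TIS inequality.
\end{proof}

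Every $f\in C_c^\infty(\R)$ satisfies $\int|\hat f|^2/\mu<\infty$, and so belongs to the Cameron--Martin space. Fix $h\ge0$ in $C_c^\infty(-1,0)$ with Cameron--Martin norm one, and set $h_x=h(\cdot-x)$. Let $N_x=N_0\circ\theta_x$ be the standard Gaussian variable such that $V-N_xh_x$ is independent of $N_x$. Resampling $N_x$ gives, for every functional $f\ge0$,
\begin{equation}\label{eq:res1}
\be f(V)=\be\int_\R f(V+uh_x)\,p(N_x+u)\,du .
\end{equation}
Notice that $p(N_x+u)\le\Xi e^{-K|u|}$ for every fixed $K$.

Now let $a<b$ and $r=b-a$. The correlation $\rho_r=\be[N_aN_{b+1}]$ is continuous in $r\ge0$ and tends to $0$ by the Riemann--Lebesgue lemma. Since $h_a$ and $h_{b+1}$ have disjoint supports, $\sup_{r\ge0}|\rho_r|<1$. Resampling both variables gives
\begin{equation}\label{eq:res2}
\be f(V)=\be\iint f(V+uh_a+u'h_{b+1})\,p_{ab}(u,u')\,du\,du' .
\end{equation}
Here $p_{ab}(u,u')$ is the density of $\mathcal N(0,\Gamma^{-1})$ at the point $\Gamma^{-1}(N_a,N_{b+1})+(u,u')$, and $\Gamma$ is the covariance of $(N_a,N_{b+1})$. This function is bounded and Lipschitz, with deterministic constants. For every $K$, the explicit formula and its derivative in $\rho_r$ give
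\begin{equation}\label{eq:dens}
p_{ab}(u,u')\le B_K,\qquad|p_{ab}(u,u')-p(N_a+u)p(N_{b+1}+u')|\le|\rho_r|B_K,
\end{equation}
where $B_K=C_K\exp\{C_K(|N_a|+|N_{b+1}|)-K(|u|+|u'|)\}$.

\subsection{Local estimates}
In the rest of this section $V=W'$ is deterministic, with $W$ continuous. The equation $(\ch-E)\psi=g$ means that $\psi$ and $z=\psi'-W\psi$ are absolutely continuous, and
\begin{equation}\label{eq:system}
\psi'=W\psi+z,\qquad z'=-(W^2+E)\psi-Wz-g .
\end{equation}
Then $\psi$ is $C^1$, and the Wronskian satisfies $\det(\Psi,\Phi)'=\phi\,\ch\psi-\psi\,\ch\phi$. The substitution $\psi=e^{\int W}v$ turns \eqref{eq:system} into a regular Sturm--Liouville equation. Thus Sturm's theory applies, and Dirichlet operators on bounded intervals have simple discrete spectrum \cite{We}. The transfer matrix $T_{x,y}\in SL_2(\R)$ maps $\Psi(x)$ to $\Psi(y)$ for solutions of $\ch\psi=E\psi$. It only depends on $V$ between $x$ and $y$.

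Fix $J=[x-1,x]$, and let $M\ge1$ bound the oscillation of $W$ on $J$.

\begin{lemma}\label{lem:local}
If $(\ch-E)\psi=g$ on $J$, then
\[
\sup_J|\Psi|\le e^{CM}\Big(\min\Big\{\inf_J|\Psi|,\ \Big(\int h_x\psi^2\Big)^{1/2}\Big\}+\|g\|_{L^2(J)}\Big).
\]
Consequently, for the Dirichlet operator on any bounded interval containing $J$,
\begin{equation}\label{eq:HS}
\sum_i\frac{\phi_i(y)^2}{1+(E_i-E)^2}\le e^{CM},\qquad y\in J .
\end{equation}
\end{lemma}

\begin{proof}
Normalize $W(x)=0$. In the variables $(\psi,z/M)$ the matrix of \eqref{eq:system} has norm at most $CM$. Gronwall's lemma then gives the bound involving $\inf_J|\Psi|$.

Next, let $\phi$ be a homogeneous solution such that $\Phi(x)$ is a unit vector orthogonal to $\Psi(x)$. The Wronskian $\det(\Psi,\Phi)$ has modulus $|\Psi(x)|$ at $x$, and it varies by at most $e^{CM}\|g\|_{L^2(J)}$ on $J$. Let $\chi$ be a smooth function of integral one, with compact support in $\{h_x>0\}$. Then $\int\chi\det(\Psi,\Phi)=\int\psi\,(2\chi\phi'+\chi'\phi)$, which gives the second bound.

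Finally, the sum in \eqref{eq:HS} is the squared norm of $\psi\mapsto\psi(y)$ for the graph norm of $\ch-E$.
\end{proof}

\subsection{Varying one coupling constant}
Let $\psi_-$ and $\psi_+$ be nonzero solutions at energy $E$, square integrable to the left and to the right of $J$ respectively. Let $\psi_-^u$ be the solution for the potential $V+uh_x$ which equals $\psi_-$ to the left of $J$. By the Wronskian identity and Lemma~\ref{lem:local}, the argument of $\Psi_-^u(x)$ is monotone in $u$, with speed
\begin{equation}\label{eq:speed}
\frac{\int h_x(\psi_-^u)^2}{|\Psi_-^u(x)|^2}\in\big[e^{-C(M+|u|)},e^{C(M+|u|)}\big].
\end{equation}
By Sturm comparison, this argument is unbounded as $u\to-\infty$.

We call $u$ a \emph{root} if $\Psi_-^u(x)$ is parallel to $\Psi_+(x)$. The set $\crr_x$ of roots is nonempty. For $u\in\crr_x$ we glue the two solutions into a real function $\psi_{x,u}$ of unit $L^2$ norm, and we set
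\[
\beta_{x,u}=\int h_x\psi_{x,u}^2,\qquad X_{x,u}=\int y\,\psi_{x,u}(y)^2\,dy .
\]

\begin{lemma}\label{lem:avg}
For $K$ large enough, $y\in J$ and $v\ne0$, we have
\begin{equation}\label{eq:roots}
\int e^{-K|u|}\1_{\{\sin(\Psi_-^u(x),v)\le\varepsilon\}}\,du\le e^{CM}\varepsilon,\qquad
\sum_{u\in\crr_x}e^{-K|u|}\frac{\psi_{x,u}(y)^2}{\beta_{x,u}}\le e^{CM}.
\end{equation}
Let $E_i^u,\phi_i^u$ be the Dirichlet eigenpairs of $\ch+uh_x$ on a bounded interval containing $J$, and let $\psi_\pm$ vanish at its endpoints. Then for $f\ge0$, even in its last argument,
\begin{equation}\label{eq:KR}
\int\sum_if(u,E_i^u,\phi_i^u)\,du=\int\sum_{u\in\crr_x(E)}\frac{f(u,E,\psi_{x,u})}{\beta_{x,u}}\,dE .
\end{equation}
In particular, the measure $\int e^{-K|u|}\sum_i\phi_i^u(y)^2\delta_{E_i^u}\,du$ has density at most $e^{CM}$ on $I$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:speed} on each interval $[j,j+1]$. This interval contains at most $e^{C(M+|j|)}$ roots, and its part where the sine is at most $\varepsilon$ has measure at most $\varepsilon e^{C(M+|j|)}$. Together with Lemma~\ref{lem:local}, this gives \eqref{eq:roots}. Each $E_i^u$ is smooth in $u$, with derivative $\int h_x(\phi_i^u)^2>0$. Thus \eqref{eq:KR} is a change of variables.
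\end{proof}

The same statements hold with left and right exchanged.

\section{Lyapounov exponent and density of states}

We now prove Theorem~\ref{thm:1}, together with quantitative decay estimates. Recall that $\ga(E)$ is the almost sure limit of $r^{-1}\log\|T_{0,r}\|$.

\subsection{Growth of transfer matrices}

\begin{proposition}\label{prop:growth}
There is $c_1>0$ such that for $E\in I$ and integers $r\ge1$,
\[
\bp(\log\|T_{0,r}\|\le c_1r)\le Ce^{-cr^\ka}.
\]
In particular $\ga(E)\ge c_1$.
\end{proposition}

\begin{proof}
\emph{Step 1: An independent component.} Take a nonzero $k\in C_c^\infty(0,1)$ with $\int k=0$, and set $k_j=k(\cdot-j)$. Sobolev's inequality applied to $x\mapsto\langle\phi,k(\cdot-x)\rangle$ gives
\[
\sum_{j\in\mathbb Z}\langle\phi,k_j\rangle^2\le C\int|\hat\phi|^2|\hat k|^2(1+\xi^2)\,d\xi .
\]
Since $\hat k(0)=0$, this is at most $\int|\hat\phi|^2\mu$ once $k$ is multiplied by a small constant. We may therefore realize $V=V^0+\sum_j\zeta_jk_j$, where the $\zeta_j$ are independent standard Gaussians, independent of $V^0$. Given $V^0$, the matrices $T_{j,j+1}$ are independent.

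\emph{Step 2: A spectral gap.} Let $SL_2(\R)$ act unitarily on $L^2$ of the projective line, with its uniform probability, by
\[
(\pi(B)f)(v)=|B^{-1}v|^{-1}f(B^{-1}v/|B^{-1}v|).
\]
Then $\langle\pi(B)1,1\rangle\ge\|B\|^{-1}$, and the measure $|\pi(B)f|^2dv$ is the image of $|f|^2dv$ under $B$. Let $B(s)$ be the transfer matrix across $[0,1]$ for the potential $V^0+sk$. We claim that for every $M_0$ there is $\delta>0$ such that
\begin{equation}\label{eq:gap}
\Big\|\int\pi(B(s))\,p(s)\,ds\Big\|\le1-\delta
\end{equation}
whenever $E\in I$ and the primitive $W^0$ of $V^0$ oscillates by at most $M_0$ on $[0,1]$.

Suppose that the norm tends to $1$ along a sequence of such data. We may use the coordinates $(\psi,\psi'-W^0\psi)$ with $W^0(0)=0$, because this multiplies $B(s)$ by a matrix independent of $s$. The coefficients of \eqref{eq:system} are then bounded, and we extract weak-$*$ limits. For each $s$, the matrices $B_l(s)$ of the sequence converge to the transfer matrix $B(s)$ of a system
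\[
\psi'=w\psi+z,\qquad z'=(q+sk)\psi-wz,\qquad w,q\in L^\infty(0,1).
\]
By assumption there are unit vectors $f_l,f_l'$ with $\int\|\pi(B_l(s))f_l-f_l'\|^2p(s)\,ds\to0$. Let $\mathfrak m,\mathfrak m'$ be weak limits of $|f_l|^2dv$ and $|f_l'|^2dv$ along a subsequence. Then $B(s)\mathfrak m=\mathfrak m'$ for almost every $s$, and hence for all real $s$ by continuity.

Since $k>0$ somewhere, Sturm comparison shows that the argument of $B(s)v$ is unbounded as $s\to-\infty$, for every $v\neq0$. So the direction of $B(s)v$ is never constant in $s$. If $\mathfrak m$ has atoms, $B(s)$ maps its finitely many heaviest atoms to those of $\mathfrak m'$. By continuity their images are constant, which is impossible.

If $\mathfrak m$ has no atoms, its stabilizer is compact. Indeed, an unbounded sequence in $SL_2(\R)$ has a subsequence which sends all directions but one to a single limit. Thus $B$ is bounded on $\R$. On the other hand $B$ is entire, and the variables $(\psi,z/\sqrt{1+|s|})$ show that $\|B(s)\|\le Ce^{C\sqrt{|s|}}$. By the Phragm\'en--Lindel\"of principle $B$ is constant, which is again impossible. This proves \eqref{eq:gap}.

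\emph{Step 3: Conclusion.} The oscillation of $W^0$ on $[j,j+1]$ is at most $M(j)+C|\zeta_j|$. Let $\mathcal B$ be the event that it is at most $M_0$ for at least half of the indices $0\le j<r$. For $M_0$ large, Lemma~\ref{lem:conc} gives $\bp(\mathcal B^c)\le Ce^{-cr^\ka}$. On $\mathcal B$, conditional independence and \eqref{eq:gap} give
\[
\be[\|T_{0,r}\|^{-1}\mid V^0]\le\big\langle\be[\pi(T_{0,r})\mid V^0]1,1\big\rangle\le(1-\delta)^{r/2}.
\]
Markov's inequality finishes the proof.
\end{proof}

\subsection{One-sided solutions}
Let $\Lambda$ be either $\R$ or a bounded interval of length at least $2$. If $\Lambda$ is bounded, $\psi_-$ and $\psi_+$ denote nonzero solutions vanishing at its left and right endpoint. If $\Lambda=\R$, they denote the solutions decaying at rate $\ga(E)$ at $-\infty$ and $+\infty$. These exist almost surely by Oseledets' theorem.

\begin{proposition}\label{prop:Z}
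For $E\in I$ and $x\in\Lambda$ there is a random variable $Z(x)\ge M(x)$ such that $\bp(Z(x)\ge s)\le Ce^{-cs^\ka}$, and such that for $x',y\in\Lambda$ with $|x'-x|\le1$,
\begin{equation}\label{eq:Z}
|\Psi_\pm(y)|\le e^{Z(x)-c|y-x'|}|\Psi_\pm(x')|\qquad\text{if }\pm(y-x')\ge0 .
\end{equation}
When $\Lambda=\R$ we can also require $Z(x)=Z(0)\circ\theta_x$ and
\begin{equation}\label{eq:angle}
\sin(\Psi_-(x'),\Psi_+(x'))\ge e^{-Z(x)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $[y,y+1]\subset\Lambda$, and let $v\neq0$ be a random vector which is unchanged when multiples of $h_{y+1}$ are added to $V$. By \eqref{eq:res1} and \eqref{eq:roots},
\begin{equation}\label{eq:anti}
\bp(\sin(\Psi_+(y),v)\le\varepsilon)\le C\varepsilon .
\end{equation}
Take $y=x+j$ with $j\ge1$ an integer, and let $v$ be a most contracted direction of $T_{y,x}$. Then $|\Psi_+(x)|\ge\|T_{x,y}\|\sin(\Psi_+(y),v)\,|\Psi_+(y)|$.

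For $s\ge1$, consider the event $|\Psi_+(x+j)|>e^{s-c_1j/2}|\Psi_+(x)|$. If $j\le s/c_1$, its probability is at most $Ce^{-s/2}$, by \eqref{eq:anti} and $\|T_{x,y}\|\ge1$. For every $j$ it is at most $Ce^{-cj^\ka}$, by \eqref{eq:anti} and Proposition~\ref{prop:growth}. The sum over $j$ is therefore at most $Ce^{-cs^\ka}$.

Lemma~\ref{lem:local} extends the bound to real $y$, up to the end of $\Lambda$, and to the base point $x'$. The cost is absorbed by $CM(x)+\sup_j(CM(x+j)-c_1j/4)$, which has exponential tails. The solution $\Psi_-$ is treated symmetrically. Finally, \eqref{eq:anti} with $v=\Psi_-(x)$ and Lemma~\ref{lem:local} give \eqref{eq:angle}. We let $Z(x)$ be the smallest admissible value.
\end{proof}

For $u\in\crr_x$ put $\zeta=Z(x)+|u|$. Lemma~\ref{lem:local}, \eqref{eq:Z} and the normalization of $\psi_{x,u}$ yield
\begin{equation}\label{eq:rootfn}
|\Psi_{x,u}(y)|\le e^{C\zeta-c|y-x|},\qquad
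\min\Big\{\inf_{[x-1,x]}|\Psi_{x,u}|,\ \beta_{x,u}\Big\}\ge e^{-C\zeta},\qquad
|X_{x,u}-x|\le C\zeta .
\end{equation}

\subsection{Eigenvalues and eigenfunctions}

\begin{proposition}\label{prop:dos}
The function $n$ of Theorem~\ref{thm:1} exists, and it is continuous and positive. With the roots defined from $\Lambda=\R$, it is given by
\begin{equation}\label{eq:n}
n(E)=\be\sum_{u\in\crr_x}p(N_x+u)\frac{\psi_{x,u}(y)^2}{\beta_{x,u}},\qquad y\in\{x-1,x\}.
\end{equation}
\end{proposition}

\begin{proof}
The sum in \eqref{eq:n} does not depend on the normalization of $\psi_{x,u}$. It is thus a random function of $E$ and of the directions of $\Psi_-(x-1)$ and $\Psi_+(x)$. By \eqref{eq:speed} and \eqref{eq:roots}, this function is continuous and bounded by $\Xi$. By \eqref{eq:res1} and \eqref{eq:KR}, its expectation with the directions coming from $\Lambda=[-L,L]$ is a continuous density for the measure $\be\sum_i\phi_i(y)^2\delta_{E_i}$. These densities are uniformly bounded on $I$.

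Write $\Psi_+^L$ for the finite volume solution. Since Wronskians are constant,
\[
\sin(\Psi_+^L(x),\Psi_+(x))\le\frac{|\Psi_+^L(L)|\,|\Psi_+(L)|}{|\Psi_+^L(x)|\,|\Psi_+(x)|}.
\]
By \eqref{eq:Z} this tends to $0$ in probability as $L-x\to\infty$, uniformly in $E\in I$. The same holds on the left. So the densities converge uniformly on $I$ to the right side of \eqref{eq:n} as $L-|y|\to\infty$. In particular the limit is continuous and is the same for both choices of $y$. Averaging over $y\in[-L,L]$ identifies it as $n$. It is positive because $\crr_x\neq\emptyset$, and because $\psi_+(x)\ne0$ almost surely by \eqref{eq:anti}.
\end{proof}

Theorem~\ref{thm:1} is now proved. We measure the tails of the eigenfunctions on $[-L,L]$ by
\[
\cq_R(x)=\sum_{E_i\in I}\phi_i(x)^2\int_{|y-x|\ge R}(1+|y-x|^2)\,\phi_i(y)^2\,dy .
\]

\begin{proposition}\label{prop:Q}
For every $q\ge1$ we have $\|\cq_R(x)\|_{L^q(\bp)}\le C_qe^{-c_qR^\ka}$, uniformly in $L\ge1$, $|x|\le L$ and $R\ge0$.
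\end{proposition}

\begin{proof}
Let $Q_y=\sum_{E_i\in I}\phi_i(x)^2\int_y^{y+1}\phi_i^2$. By \eqref{eq:HS} we have $Q_y\le e^{CM(x)}$. Apply \eqref{eq:res1} and \eqref{eq:KR} with whichever of $h_x$ and $h_{x+1}$ is supported in $[-L,L]$, say $h_x$. By \eqref{eq:roots} and \eqref{eq:rootfn},
\[
\be Q_y\le\int_I\be\big[\Xi\min(1,e^{CZ(x)-c|y-x|})\big]\,dE\le Ce^{-c|y-x|^\ka}.
\]
Now use $\be Q_y^q\le(\be Q_y)^{1/2}(\be Q_y^{2q-1})^{1/2}$ and sum over unit intervals.
\end{proof}

\section{Resonant pairs}

In this section we express $\mathcal T_L(\nu,F)$ through solutions at the single energy $E$. From now on $E$ and $F$ are fixed, $I=[E-1,E+1]$, and $\nu$ is small. The objects $\psi_\pm$, $Z$ and $\crr_x$ refer to $\Lambda=\R$. We set
\[
\la=\log(1/\nu),\qquad\ell=\la^{2/\ka},
\]
so that $e^{-c\ell^\ka}=O(\nu^\infty)$.

For $i\ne j$, the weight $D_{ab}(i,j)=(\phi_i(a)\phi_j(b)-\phi_i(b)\phi_j(a))^2$ has integral one over $\{a<b\}$. Therefore
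\begin{equation}\label{eq:Y}
\mathcal T_L(\nu,F)=\frac1{2L}\iint_{a<b}\be Y_{ab}\,da\,db,\qquad
Y_{ab}=\sum_{i<j}F\Big(\frac{E_i-E}{\nu},\frac{E_j-E}{\nu}\Big)x_{ij}^2D_{ab}(i,j).
\end{equation}

\subsection{A conditional Minami estimate}

\begin{lemma}\label{lem:minami}
Let $-L+1\le a<b\le L-1$ and $0<\eta\le1$. Let $\Delta(u,u')$ be the sum of $D_{ab}(i,j)$ over the pairs $i<j$ of eigenvalues of $\ch+uh_a+u'h_{b+1}$ in $[E-\eta,E+\eta]$. For $K$ large and every realization of $V$,
\[
\iint e^{-K(|u|+|u'|)}\Delta(u,u')\,du\,du'\le e^{C(M(a)+M(b))}\eta^2 .
\]
\end{lemma}

\begin{proof}
Let $P$ be the spectral projection on $[E-\eta,E+\eta]$. By Lagrange's identity $\Delta$ is a Gram determinant, and so
\[
\Delta=P(a,a)P(b,b)-P(a,b)^2=P(a,a)\sup\{\psi(b)^2:\psi=P\psi,\ \|\psi\|\le1,\ \psi(a)=0\}.
\]
The restriction of such a $\psi$ to $[a,L]$ lies in the domain of the Dirichlet operator $\tilde\ch$ on $[a,L]$, and it satisfies $\|\psi\|^2+\eta^{-2}\|(\tilde\ch-E)\psi\|^2\le2$. Expanding in the eigenbasis of $\tilde\ch$ gives
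\[
\Delta\le2P(a,a)\sum_k\frac{\eta^2\,\tilde\phi_k(b)^2}{\eta^2+(\tilde E_k-E)^2}.
\]
The sum does not depend on $u$. By Lemma~\ref{lem:avg}, the weighted integral of $P(a,a)$ over $u$ is at most $e^{CM(a)}\eta$, whatever the value of $u'$. We then integrate the sum over $u'$. The terms with $\tilde E_k\in I$ give at most $e^{CM(b)}\eta$ by Lemma~\ref{lem:avg}. The others give at most $e^{CM(b)}\eta^2$ by \eqref{eq:HS}.
\end{proof}

\subsection{Removing distant pairs}
Let $X$ be the position operator. For $i\neq j$ we have $x_{ij}=\langle(X-a)\phi_i,\phi_j\rangle$. Moreover
\begin{equation}\label{eq:Ybound}
|Y_{ab}|\le C\sum_{i\ne j,\ E_i,E_j\in I}x_{ij}^2\,\phi_i(a)^2\phi_j(b)^2 .
\end{equation}
Bessel's inequality gives $\int|Y_{ab}|\,db\le C\cq_0(a)$. So the points $a$ within $10\ell$ of the boundary contribute $O(\ell/L)$ to \eqref{eq:Y}.

Next, split $(X-a)\phi_i$ into its parts inside and outside $[a-\ell/2,a+\ell/2]$. Use the Cauchy--Schwarz inequality and \eqref{eq:HS} for the first part, and Bessel's inequality for the second. This gives
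\begin{equation}\label{eq:far}
\be\int_{b>a+\ell}|Y_{ab}|\,db\le C\,\be\Big[\ell^2e^{CM(a)}\int_{|y-a|\le\ell/2}\cq_{\ell/2}(y)\,dy+\cq_{\ell/2}(a)\Big]=O(\nu^\infty).
\end{equation}

We now fix $a$ with $|a|\le L-10\ell$, and $b\in(a,a+\ell]$. Set $\Lambda_k=[a-2k\ell,a+2k\ell]$. Call $\phi_i$ \emph{local} if $E_i\in I$ and $\int_{\Lambda_2}\phi_i^2\ge\frac12$. Let $Y^{\rm loc}$ be the part of $Y_{ab}$ in which both eigenfunctions are local. Define
\[
\ca=\Big\{\int_{\Lambda_2}\cq_{2\ell}(y)\,dy\le\nu^{100}\Big\},
\]
so that $\bp(\ca^c)=O(\nu^\infty)$. On $\ca$ we have
\begin{equation}\label{eq:A}
\int_{\Lambda_3^c}(1+|y-a|^2)\phi_i(y)^2dy\le C\nu^{100}\ \text{ for local }\phi_i,\qquad
\sum_{E_i\in I,\ \phi_i\text{ not local}}\int_{\Lambda_1}\phi_i^2\le2\nu^{100}.
\end{equation}
A non-local eigenfunction has at least half of its mass outside $\Lambda_2$. So \eqref{eq:Ybound} and $|x_{ij}|\le\|(X-a)\phi_i\|$ give
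\[
|Y_{ab}-Y^{\rm loc}\1_\ca|\le Ce^{CM(b)}\big(\cq_{2\ell}(a)+\cq_0(a)\1_{\ca^c}\big)+C\cq_0(a)\cq_{2\ell}(b).
\]
By Proposition~\ref{prop:Q},
\begin{equation}\label{eq:loc}
\be Y_{ab}=\be[Y^{\rm loc}\1_\ca]+O(\nu^\infty).
\end{equation}

\subsection{The two-level approximation}
For a real symmetric $2\times2$ matrix $A$ with eigenvalues $e\le e'$, set
\[
\tilde F(A)=F(e,e')\frac{A_{12}^2}{(e'-e)^2},\qquad
G(\tau)=\iint\tilde F\begin{pmatrix}e_1&\tau\\ \tau&e_2\end{pmatrix}de_1\,de_2 .
\]
The fraction is bounded, and its gradient is at most $C/(e'-e)$. Since $|F|\le C(e'-e)$, the function $\tilde F$ is Lipschitz with compact support. The function $G$ is continuous, vanishes for large $\tau$, and satisfies $|G(\tau)|\le C\tau$ for $\tau>0$.

Put $e_1-e_2=(e'-e)\cos\varsigma$ and $2\tau=(e'-e)\sin\varsigma$ with $\varsigma\in(0,\pi)$. Then $de_1de_2\,d\tau/\tau=de\,de'\,d\varsigma/\sin\varsigma$ and $\tilde F=\frac14F\sin^2\varsigma$. Hence
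\begin{equation}\label{eq:G}
\int_0^\infty G(\tau)\frac{d\tau}{\tau}=\frac12\iint_{e<e'}F .
\end{equation}

For a pair of roots $(u_0,u_0')\in\crr_a\times\crr_{b+1}$, we write $\psi_a,\beta_a,X_a$ for the objects attached to $(a,u_0)$, and $\psi_b,\beta_b,X_b$ for those attached to $(b+1,u_0')$. On $[a,b]$, the function $\psi_a$ is a multiple of $\psi_+$ and $\psi_b$ is a multiple of $\psi_-$. The modulus of their Wronskian there is the \emph{tunnelling amplitude}
\begin{equation}\label{eq:t}
t=\vartheta\,|\Psi_a(a)|\,|\Psi_b(b)|\sin(\Psi_-(b),\Psi_+(b)),\qquad\vartheta=\frac{|\Psi_+(b)|}{|\Psi_+(a)|}.
\end{equation}

Let $\cg$ be the event that $Z(x)\le\sqrt\la$ for all $x\in\{b+1\}\cup((a+\mathbb Z)\cap\Lambda_5)$. Then $\bp(\cg^c)=O(\la^{-\infty})$. We write $f\lessapprox g$ when $f\le e^{C\sqrt\la}g$, and $f=\tilde O(g)$ when $|f|\lessapprox g$. In particular $\ell\lessapprox1$.

Let $\crr$ be the set of pairs of roots of modulus at most $\sqrt\la+1$. Let $\mathcal O$ be the union of the squares of half-side $\nu^{0.99}$ centered on $\crr$. On $\cg$, \eqref{eq:speed} shows that these squares are disjoint and that $\#\crr\lessapprox1$.

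\begin{lemma}\label{lem:two}
Let $V\in\cg$ and $|u|,|u'|\le\sqrt\la$. Suppose that $\hat V=V+uh_a+u'h_{b+1}$ belongs to $\ca$. For $(u_0,u_0')\in\crr$ set
\[
A=\begin{pmatrix}\beta_a(u-u_0)&t\\ t&\beta_b(u'-u_0')\end{pmatrix}.
\]
Then, for $\nu$ small enough,
\begin{equation}\label{eq:two}
\Big|Y^{\rm loc}(\hat V)-\sum_{\crr}\psi_a(a)^2\psi_b(b)^2(X_b-X_a)^2\tilde F(A/\nu)\Big|\le\nu^{0.4}\,\1_{\mathcal O}(u,u').
\end{equation}
\end{lemma}

\begin{proof}
Write $\hat\ch$ for the operator with potential $\hat V$. In this proof $E_i,\phi_i$ are its eigenpairs, while $\psi_\pm$ and the roots refer to $V$.

\emph{Step 1: Approximate solutions have two degrees of freedom.} Let $\psi$ be real and supported in $\Lambda_4$. Put $g=(\hat\ch-E)\psi$ and $\delta=\|g\|$. Define
\[
\psi^1(x)=\frac{1}{\det(\Psi_+,\Psi_-)}\Big(\psi_+(x)\int_{-\infty}^x\psi_-g+\psi_-(x)\int_x^\infty\psi_+g\Big).
\]
Then $(\ch-E)\psi^1=g$. By \eqref{eq:Z} and \eqref{eq:angle}, $|\Psi^1|\lessapprox\delta$ on $\Lambda_4$.

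The difference $\psi^0=\psi-\psi^1$ solves $\ch\psi^0=E\psi^0$ outside $[a-1,a]\cup[b,b+1]$. Thus it equals $c_-\psi_-/|\Psi_-(a-1)|$ to the left of $a-1$, and $c_+\psi_+/|\Psi_+(b+1)|$ to the right of $b+1$. The numbers $c_\pm$ depend linearly on $\psi$. On $[a-1,a]$ we have $(\hat\ch-E)\psi^0=-uh_a\psi^1$, so Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:match}
\Psi^0=c_-\Psi_-^u/|\Psi_-(a-1)|+\tilde O(\delta)\quad\text{on }[a-1,a].
\end{equation}
The analogous relation holds on $[b,b+1]$. On $[a,b]$ write $\Psi^0=d_+\Psi_++d_-\Psi_-$. By \eqref{eq:angle},
\begin{equation}\label{eq:trans}
|d_+\Psi_+(x)|+|d_-\Psi_-(x)|\lessapprox|\Psi^0(x)|,\qquad x\in[a,b].
\end{equation}
Use this at $x=a$ for $d_+$ and at $x=b$ for $d_-$, and then apply \eqref{eq:Z}. We obtain
\begin{equation}\label{eq:dof}
\|\psi\|\lessapprox|c_-|+|c_+|+\delta .
\end{equation}

\emph{Step 2: Counting local eigenfunctions.} By \eqref{eq:A} and Lemma~\ref{lem:local}, a local eigenfunction can be smoothly cut off to $\Lambda_4$ with an error $O(\nu^{40})$ in the graph norm.

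Suppose that three local eigenfunctions satisfy $|E_i-E|\le\nu^{1/2}$. Some unit combination of their cut-off versions has $c_-=c_+=0$ and $\delta\lessapprox\nu^{1/2}$. This contradicts \eqref{eq:dof}. Hence there are at most two of them.

Suppose now that $Y^{\rm loc}(\hat V)\ne0$. Then two local eigenfunctions satisfy $|E_i-E|\le C\nu$. Take a unit combination of their cut-off versions with $c_+=0$. It has $\delta\lessapprox\nu$, and therefore $|c_-|\gtrapprox1$ and $|\Psi^0(b)|\lessapprox\nu$. By \eqref{eq:trans} at $b$ and \eqref{eq:Z}, we get $|d_+\Psi_+(b)|\lessapprox\nu$ and $|d_-\Psi_-(a)|\lessapprox\nu$. Relation \eqref{eq:match} at $a$ then gives $|d_+\Psi_+(a)|\gtrapprox1$, and
\[
\vartheta\lessapprox\nu,\qquad\sin(\Psi_-^u(a),\Psi_+(a))\lessapprox\nu .
\]
By \eqref{eq:speed}, $u$ is within $\tilde O(\nu)$ of a root. The combination with $c_-=0$ gives the same conclusion for $u'$.

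So $Y^{\rm loc}(\hat V)=0$ unless
\begin{equation}\label{eq:resonant}
(u,u')\in\mathcal O\quad\text{and}\quad\vartheta\le\nu^{0.99}.
\end{equation}
By \eqref{eq:rootfn} and \eqref{eq:t}, we have $\beta_a,\beta_b\gtrapprox1$ and $\vartheta\lessapprox t\lessapprox\vartheta$. Hence the sum in \eqref{eq:two} also vanishes unless \eqref{eq:resonant} holds. In that case, only the pair of roots whose square contains $(u,u')$ can contribute. We assume \eqref{eq:resonant} and fix this pair.

\emph{Step 3: The interaction matrix.} On $[a,b]$, \eqref{eq:angle} gives $|\Psi_a||\Psi_b|\lessapprox t$. By \eqref{eq:rootfn} and \eqref{eq:Z}, it follows that $|\Psi_a|\lessapprox t$ to the right of $b$, that $|\Psi_b|\lessapprox t$ to the left of $a$, and that
\[
\int(1+|x-a|)|\psi_a\psi_b|\,dx\lessapprox\nu^{0.99}.
\]
We also have
\[
(\hat\ch-E)\psi_a=(u-u_0)h_a\psi_a+u'h_{b+1}\psi_a ,
\]
whose norm is $\tilde O(\nu^{0.99})$. The function $\psi_b$ satisfies the symmetric relation. Integrating the Wronskian identity over $[b,\infty)$ gives $|u_0'\int h_{b+1}\psi_a\psi_b|=t$. After a change of sign of $\psi_b$ if needed, the matrix of the form of $\hat\ch-E$ on $(\psi_a,\psi_b)$ is thus $A+\tilde O(\nu^{1.98})$. By \eqref{eq:rootfn} we may cut off both functions to $\Lambda_1$, with an error $O(\nu^\infty)$.

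Let $\Pi$ be the projection on the local eigenfunctions with $|E_i-E|\le\nu^{1/2}$. By the spectral theorem and \eqref{eq:A},
\[
\|(1-\Pi)\psi_a\|+\|(1-\Pi)\psi_b\|\lessapprox\nu^{0.49}.
\]
So $\Pi$ has rank at least two, and exactly two by Step 2. The Gram matrix of $(\Pi\psi_a,\Pi\psi_b)$ is $\mathrm{Id}+\tilde O(\nu^{0.98})$. Orthonormalizing gives a basis $(f_a,f_b)$ of the range of $\Pi$ which is $\tilde O(\nu^{0.49})$-close to $(\psi_a,\psi_b)$ in $L^2$. Since
\[
\langle\Pi f,(\hat\ch-E)\Pi f'\rangle=\langle f,(\hat\ch-E)f'\rangle-\langle(1-\Pi)f,(\hat\ch-E)f'\rangle,
\]
the matrix of $\hat\ch-E$ in this basis is $\hat A=A+\tilde O(\nu^{1.48})$.

\emph{Step 4: Conclusion.} Let $\phi_i,\phi_j$ be the two eigenfunctions in the range of $\Pi$. They form the only pair which can contribute to $Y^{\rm loc}(\hat V)$. The weight $D_{ab}$ is invariant under orthogonal changes of basis. By Lemma~\ref{lem:local}, the values of $f_a,f_b$ at $a$ and $b$ are $\tilde O(\nu^{0.49})$-close to those of $\psi_a,\psi_b$. Hence
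\[
D_{ab}(i,j)=\psi_a(a)^2\psi_b(b)^2+\tilde O(\nu^{0.49}).
\]
By \eqref{eq:A}, the matrix of $X$ in the basis $(f_a,f_b)$ is $\mathrm{diag}(X_a,X_b)+\tilde O(\nu^{0.49})$. Diagonalizing $\hat A$ therefore gives
\[
x_{ij}^2=(X_b-X_a)^2\frac{\hat A_{12}^2}{(E_j-E_i)^2}+\tilde O(\nu^{0.49}).
\]
Finally $\tilde F(\hat A/\nu)=\tilde F(A/\nu)+\tilde O(\nu^{0.48})$, because $\tilde F$ is Lipschitz. This proves \eqref{eq:two}.
\end{proof}

We can now integrate out the two coupling constants. For $r=b-a$, define
\begin{equation}\label{eq:m}
m_\nu(r)=\be\sum_{(u_0,u_0')\in\crr_a\times\crr_{b+1}}p_{ab}(u_0,u_0')\,\frac{\psi_a(a)^2}{\beta_a}\,\frac{\psi_b(b)^2}{\beta_b}\,(X_b-X_a)^2\,G(t/\nu).
\end{equation}
By stationarity this depends neither on $a$ nor on $L$.

\begin{proposition}\label{prop:reduction}
We have
\[
\limsup_{L\to\infty}\Big|\mathcal T_L(\nu,F)-\nu^2\int_0^\ell m_\nu(r)\,dr\Big|=\nu^2\,O(\la^{-\infty}).
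\]
\end{proposition}

\begin{proof}
By \eqref{eq:Y}, \eqref{eq:far} and \eqref{eq:loc}, it suffices to prove that
\[
\be[Y^{\rm loc}\1_\ca]=\nu^2\big(m_\nu(r)+O(\la^{-\infty})\big)
\]
uniformly in $a$, $r\le\ell$ and $L$. Apply \eqref{eq:res2} to the left side.

By \eqref{eq:A}, the integrand is at most $C\ell^2\Delta(u,u')$ in modulus, with $\eta=C\nu$. Lemma~\ref{lem:minami} and \eqref{eq:dens} show that the region where $V\notin\cg$ or $\max(|u|,|u'|)>\sqrt\la$ contributes at most
\begin{equation}\label{eq:bad}
\nu^2\ell^2\,\be\big[\Xi\,(\1_{\cg^c}+e^{-\sqrt\la})\big]=\nu^2\,O(\la^{-\infty}).
\end{equation}

On the remaining region we use Lemma~\ref{lem:two}. The area of $\mathcal O$ is $\tilde O(\nu^{1.98})$, so the error in \eqref{eq:two} contributes $O(\nu^{2.3})$. The sum in \eqref{eq:two} is $\tilde O(1)$. We may thus drop the condition $\hat V\in\ca$ at a cost $O(\nu^\infty)$, and replace $p_{ab}(u,u')$ by $p_{ab}(u_0,u_0')$ at a cost $O(\nu^{2.3})$.

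For roots of modulus at most $\sqrt\la-1$, the integral of $\tilde F(A/\nu)$ over the region equals $\nu^2G(t/\nu)/(\beta_a\beta_b)$. For the other pairs in $\crr$ it is at most $C\nu^2/(\beta_a\beta_b)$ in modulus. It remains to restore the large roots and the event $\cg^c$. By \eqref{eq:dens}, \eqref{eq:roots} and \eqref{eq:rootfn}, all these terms are again bounded by \eqref{eq:bad}.
\end{proof}

\section{A renewal theorem}

To evaluate the integral of $m_\nu$, we study the continuous additive functional
\[
S_r=\log\frac{|\Psi_+(0)|}{|\Psi_+(r)|},\qquad S_{r+r'}=S_r+S_{r'}\circ\theta_r .
\]
Write $\ga=\ga(E)$. Oseledets' theorem gives $S_r/r\to\ga$ almost surely as $r\to\infty$, and so $\be S_1=\ga$ by the ergodic theorem. By \eqref{eq:Z} we have $S_r\ge cr-Z(0)$ for $r\ge0$. With $\omega(y)=(1+|y|)^{-8}$, it follows that
\begin{equation}\label{eq:tail}
\|\omega(S_r-\la)\|_2\le Cr^{-8}\qquad\text{for }r\ge C_1(1+|\la|).
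\end{equation}
In this section $\la$ is a real parameter, and $\|\cdot\|_q$ is the norm of $L^q(\bp)$. We set
\[
\mathcal I_\la(f,g,\varphi)=\int_0^\infty\be\big[f\cdot(g\circ\theta_r)\,\varphi(S_r-\la)\big]\,dr .
\]

\begin{proposition}\label{prop:renewal}
Let $f,g$ be functionals of $V$ with moments of all orders.

\emph{(i)} For all $\la$ we have $|\mathcal I_\la(f,g,\varphi)|\le C\|f\|_4\|g\|_4\sup|\varphi/\omega|$.

\emph{(ii)} Let $0\le w_\la(r)\le C(1+r/\la)^2$ be deterministic. Assume that $w_\la(r)\to0$ whenever $\la\to\infty$ and $r/\la\to1/\ga$. Then
\[
\lim_{\la\to\infty}\int_0^\infty w_\la(r)\,\be\big[|f|\,|g\circ\theta_r|\,\omega(S_r-\la)\big]\,dr=0 .
\]

\emph{(iii)} If $\varphi$ is continuous and $\varphi/\omega$ tends to $0$ at infinity, then
\[
\lim_{\la\to\infty}\mathcal I_\la(f,g,\varphi)=\frac{\be f\,\be g}{\ga}\int_\R\varphi .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Proof of (i).} Let $U_\la^\pm=\int_0^\infty\omega(\pm S_{\pm r}-\la)\,dr$. Since $-S_{-r}=S_r\circ\theta_{-r}$, \eqref{eq:tail} shows that $U_\la^\pm\in L^2$. Stationarity also gives, for $g\ge0$,
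\begin{equation}\label{eq:dual}
\be\int_0^\infty(g\circ\theta_{\pm r})\,\omega(\pm S_{\pm r}-\la)\,dr=\be[g\,U_\la^\mp].
\end{equation}
We have $\omega(y)\omega(y')\le C\omega(y-y')(\omega(y)+\omega(y'))$. With $U=U_0^++U_0^-$, this implies
\[
(U_\la^\pm)^2\le C\int_0^\infty(U\circ\theta_{\pm r})\,\omega(\pm S_{\pm r}-\la)\,dr .
\]
So $\|U_\la^\pm\|_2^2\le C\|U\|_2\|U_\la^\mp\|_2$ by \eqref{eq:dual}, and therefore $\sup_\la\|U_\la^\pm\|_2<\infty$. By the Cauchy--Schwarz inequality and \eqref{eq:dual},
\[
\mathcal I_\la(|f|,|g|,\omega)^2\le\be[f^2U_\la^+]\,\be[g^2U_\la^-],
\]
which gives (i).

\emph{Step 2: Proof of (ii).} By the same Cauchy--Schwarz argument, it suffices to show that $\int_0^\infty w_\la(r)^2\omega(S_r-\la)\,dr\to0$ in $L^{3/2}$. The range $r\ge C_1(1+\la)$ is negligible by \eqref{eq:tail}. On the remaining range the integral is at most $\delta_\la U_\la^++C\la^{-3}$. Here $\delta_\la$ is the supremum of $w_\la(r)^2$ over the $r$ in that range with $|S_r-\la|\le\sqrt\la$. The variables $\delta_\la$ are bounded, and they tend to $0$ almost surely because $S_r/r\to\ga$. We conclude with H\"older's inequality.

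\emph{Step 3: Invariance of weak limits.} We turn to (iii). By (i), we may assume that $\varphi\in C_c^1$, and that $g$ is bounded and depends only on $V$ in a bounded interval. Set
\[
R_\la(V,y)=\int_0^\infty(g\circ\theta_r)\,\varphi(S_r-\la-y)\,dr .
\]
By Step 1, this family is bounded in $L^2(\bp\otimes\omega(y)dy)$. Let $R$ be a weak limit along a sequence $\la\to\infty$. We claim that, almost everywhere,
\begin{equation}\label{eq:inv}
R(\theta_xV,y)=R(V,y+S_x),\qquad R(V+sh_x,y)=R(V,y-c_{s,x}(V)),
\end{equation}
for any given $x>1$ and $s\in\R$. Here $c_{s,x}=\log(|\Psi_+^{s}(0)|/|\Psi_+(0)|)$, where $\psi_+^{s}$ is the solution for $V+sh_x$ which equals $\psi_+$ to the right of $x$.

Indeed, for large $r$, adding $sh_x$ to $V$ leaves $g\circ\theta_r$ unchanged and adds $c_{s,x}$ to $S_r$. So for almost every $(V,y)$, both identities hold for $R_\la$ once $\la$ is large. By the Banach--Saks theorem, $R$ is an almost everywhere limit of Ces\`aro means of such $R_\la$. All the maps in \eqref{eq:inv} preserve null sets, by stationarity and the Cameron--Martin theorem. This proves the claim.

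\emph{Step 4: The limit is constant.} To the left of $x-1$, write $\Psi_+^s=d_s\Psi_++d_s'\Psi_-$. Then $d_s=D_s\circ\theta_x$, where $D_s$ is the same coefficient for $x=0$. The function $s\mapsto D_s$ is continuous and $D_0=1$. It vanishes exactly on the nonempty discrete set $\crr_0$. For fixed $s$ we have $D_s\ne0$ almost surely, by \eqref{eq:angle} and the Cameron--Martin theorem.

The law of $|d_s'\Psi_-(x-1)|/|\Psi_+(x-1)|$ does not depend on $x$. So \eqref{eq:Z} gives $|d_s'\Psi_-(0)|/|\Psi_+(0)|\to0$ in probability as $x\to\infty$. Therefore
\begin{equation}\label{eq:cD}
c_{s,x}-\log|D_s|\circ\theta_x\to0\quad\text{in probability}.
\end{equation}

On the other hand, $R(V+sh_x,y)\to R(V,y)$ in measure as $x\to\infty$. To see this, approximate $R$ by functions depending on $V$ in a bounded interval, and note that the Cameron--Martin densities of the shifts $sh_x$ are bounded in $L^2$. Now define
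\[
\mathfrak d(V,c)=\int\min(1,|R(V,y)-R(V,y-c)|)\,\omega(y)\,dy .
\]
This function is bounded, and it is continuous in $c$. By \eqref{eq:inv} we have $\be\,\mathfrak d(V,c_{s,x})\to0$. By \eqref{eq:cD} and mixing, the same expectation converges to the integral of $c\mapsto\be\,\mathfrak d(V,c)$ against the law of $\log|D_s|$.

Hence $\log|D_s|$ belongs almost surely to the closed subgroup $\mathcal P=\{c:\be\,\mathfrak d(V,c)=0\}$ of $\R$. This holds simultaneously for all rational $s$, and then for all $s\notin\crr_0$ by continuity. As $s$ moves from $0$ to a nearest root, $\log|D_s|$ goes continuously from $0$ to $-\infty$. So $\mathcal P=\R$, which means that $R$ does not depend on $y$. By \eqref{eq:inv} and ergodicity, $R$ is a constant.

\emph{Step 5: The value of the constant.} Let $\bar\varphi(y)=\int_{-\infty}^y\varphi$ and $\Theta_\la(r)=\be[(g\circ\theta_r)\,\bar\varphi(S_r-\la)]$. Since $S_r-S_1=S_{r-1}\circ\theta_1$,
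\[
\be\int_0^{S_1}R_\la(V,y)\,dy=\int_0^\infty\big(\Theta_\la(r)-\Theta_\la(r-1)\big)\,dr=\be g\int\varphi-\int_{-1}^0\Theta_\la(r)\,dr .
\]
The last integral tends to $0$ as $\la\to\infty$. As $S_1$ has moments of all orders, the left side is a continuous linear functional of $R_\la$. Along our sequence it converges to $R\,\be S_1=\ga R$. Thus every weak limit equals $\ga^{-1}\be g\int\varphi$.

Finally, the functions $y\mapsto\be[fR_\la(V,y)]$ are uniformly Lipschitz by (i). Their weak convergence therefore implies convergence at $y=0$, which is (iii).
\end{proof}

\section{Low frequency conductivity}

We combine the last two sections to obtain our main results.

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Take $a=0$ and $b=r$ in \eqref{eq:m}, and put $\varphi(y)=G(e^{-y})$. This function is continuous and $|\varphi(y)|\le Ce^{-|y|}$. By \eqref{eq:t},
\[
G(t/\nu)=\varphi(S_r+\upsilon+\upsilon'-\la),
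\]
where
\[
\upsilon=-\log|\Psi_a(a)|,\qquad\upsilon'=-\log\big(|\Psi_b(b)|\sin(\Psi_-(b),\Psi_+(b))\big).
\]
By \eqref{eq:rootfn} and \eqref{eq:angle},
\[
|\upsilon|+|X_a|\le C(Z(0)+|u_0|),\qquad|\upsilon'|+|X_b-r|\le C(Z(r+1)+|u_0'|).
\]
Moreover $|\varphi(y+\upsilon+\upsilon')|\le C\omega(y)/(\omega(\upsilon)\omega(\upsilon'))$.

We now make three changes in $\la^{-2}\int_0^\ell m_\nu(r)\,dr$. We replace $p_{ab}(u_0,u_0')$ by the product $p(N_0+u_0)p(N_{r+1}+u_0')$, we replace $\la^{-2}(X_b-X_a)^2$ by $\ga^{-2}$, and we extend the integral to $(0,\infty)$. By the bounds above, \eqref{eq:dens} and \eqref{eq:roots}, the total error is at most an integral of the form in Proposition~\ref{prop:renewal}(ii), with
\[
w_\la(r)=\Big|\frac{r^2}{\la^2}-\frac1{\ga^2}\Big|+\Big(1+\frac r\la\Big)^2\Big(|\rho_r|+\frac1\la+\1_{\{r>\ell\}}\Big).
\]
Hence the error tends to $0$, and
\begin{equation}\label{eq:marks}
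\frac1{\la^2}\int_0^\ell m_\nu(r)\,dr=\frac1{\ga^2}\int_0^\infty\be\iint\varphi(S_r+\upsilon+\upsilon'-\la)\,\mathsf A(d\upsilon)\,(\mathsf B\circ\theta_r)(d\upsilon')\,dr+o(1),
\end{equation}
with the random measures
\begin{align*}
\mathsf A&=\sum_{u\in\crr_0}p(N_0+u)\frac{\psi_{0,u}(0)^2}{\beta_{0,u}}\,\delta_{-\log|\Psi_{0,u}(0)|},\\
\mathsf B&=\sum_{u\in\crr_1}p(N_1+u)\frac{\psi_{1,u}(0)^2}{\beta_{1,u}}\,\delta_{-\log(|\Psi_{1,u}(0)|\sin(\Psi_-(0),\Psi_+(0)))}.
\end{align*}
By \eqref{eq:n}, both measures have expected total mass $n(E)$. Their integrals of $(1+|\upsilon|)^9$ have moments of all orders.

Truncate $\upsilon$ and $\upsilon'$ to a large interval, and round them to a fine grid. The map $\upsilon\mapsto\varphi(\cdot+\upsilon)$ is continuous for the norm $\sup|\cdot/\omega|$, and this norm is at most $C/\omega(\upsilon)$. So by Proposition~\ref{prop:renewal}(i), the resulting error in \eqref{eq:marks} is arbitrarily small, uniformly in $\la$. What remains is a finite sum of terms covered by Proposition~\ref{prop:renewal}(iii). Using \eqref{eq:G}, we get
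\[
\lim_{\nu\downarrow0}\frac1{\la^2}\int_0^\ell m_\nu(r)\,dr=\frac{n(E)^2}{\ga^3}\int_\R\varphi=\frac{n(E)^2}{2\ga^3}\iint_{e<e'}F .
\]
Proposition~\ref{prop:reduction} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $\mathcal K=\{(e,e'):e\le0<e'\le e+1\}$ and $F_0=(e'-e)\1_{\mathcal K}$. Then $\sigma_L(\nu)=\pi\,\mathcal T_L(\nu,F_0)$ and $\iint F_0=\frac13$. We can bound $\1_{\mathcal K}$ from above and below by compactly supported Lipschitz functions $\chi^\pm$ which are arbitrarily close to it in $L^1$. Theorem~\ref{thm:2} applies to $(e'-e)\chi^\pm$. Since $\mathcal T_L(\nu,\cdot)$ is monotone, the result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} M. Babillot, On the mixing property for hyperbolic systems, \emph{Israel J. Math.} 129 (2002), 61--76.

\bibitem{Be} V. L. Berezinskii, Kinetics of a quantum particle in a one-dimensional random potential, \emph{Sov. Phys. JETP} 38 (1974), 620--627.

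\bibitem{CCGT} P. Chakraborty, X. Chen, B. Gao and S. Tindel, Quenched asymptotics for a 1-d stochastic heat equation driven by a rough spatial noise, \emph{Stochastic Process. Appl.} 130 (2020).

\bibitem{Ch} X. Chen, Quenched asymptotics for Brownian motion in generalized Gaussian potential, \emph{Ann. Probab.} 42 (2014), 576--622.

\bibitem{CGK} J.-M. Combes, F. Germinet and A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, \emph{J. Stat. Phys.} 135 (2009), 201--216.

\bibitem{DL20} L. Dumaz and C. Labb\'e, Localization of the continuous Anderson Hamiltonian in 1-D, \emph{Probab. Theory Related Fields} 176 (2020), 353--419.

\bibitem{DL24} L. Dumaz and C. Labb\'e, Anderson localization for the 1-d Schr\"odinger operator with white noise potential, \emph{J. Funct. Anal.} 286 (2024), 110191.

\bibitem{Fu} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963), 377--428.

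\bibitem{Go} I. Goldsheid, Exponential growth of products of non-stationary Markov-dependent matrices, \emph{Int. Math. Res. Not.} (2022).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, Multiple wells in the semi-classical limit I, \emph{Comm. Partial Differential Equations} 9 (1984), 337--408.

\bibitem{HL} Y.-S. Hsu and C. Labb\'e, Asymptotic of the smallest eigenvalues of the continuous Anderson Hamiltonian in $d\le3$, arXiv:2108.12230.

\bibitem{ISOI} D. A. Ivanov, M. A. Skvortsov, P. M. Ostrovsky and A. S. Ioselevich, Hybridization of wave functions in one-dimensional localization, \emph{Phys. Rev. B} 85 (2012), 035109.

\bibitem{KKY} K. Kim, U. Kim and J. Yi, Limit theorems for the one-dimensional parabolic Anderson model with white noise potential, arXiv:2609.19971.

\bibitem{KLP} W. Kirsch, O. Lenoble and L. Pastur, On the Mott formula for the ac conductivity and binary correlators in the strong localization regime of disordered systems, \emph{J. Phys. A} 36 (2003), 12157--12180.

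\bibitem{KLM} A. Klein, O. Lenoble and P. M\"uller, On Mott's formula for the ac-conductivity in the Anderson model, \emph{Ann. of Math.} 166 (2007), 549--577.

\bibitem{KPZ} W. K\"onig, N. Perkowski and W. van Zuijlen, Longtime asymptotics of the two-dimensional parabolic Anderson model with white-noise potential, arXiv:2009.11611.

\bibitem{KS} S. Kotani and B. Simon, Localization in general one-dimensional random systems II, \emph{Comm. Math. Phys.} 112 (1987), 103--119.

\bibitem{La} S. Lalley, A renewal theorem for a class of stationary sequences, \emph{Probab. Theory Related Fields} 72 (1986), 195--213.

\bibitem{Mi} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996), 709--725.

\bibitem{Mo} N. F. Mott, Conduction in non-crystalline systems IV. Anderson localization in a disordered lattice, \emph{Phil. Mag.} 22 (1970), 7--29.

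\bibitem{Sc} K. Schmidt, \emph{Cocycles on ergodic transformation groups}, Macmillan, 1977.

\bibitem{We} J. Weidmann, \emph{Spectral theory of ordinary differential operators}, Lecture Notes in Math. 1258, Springer, 1987.

\end{thebibliography}

\end{document}
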